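\documentclass[12pt, leqno, a4paper]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cV}{{\cal V}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\noi}{\noindent}
\newcommand{\eproof}{\hfill$\Box$\par\bigskip}

\begin{document}

\title{Surface groups over non-archimedean fields and global function fields}
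\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\pi_g$ be the fundamental group of a closed orientable surface of genus $g\ge 2$. In \cite{flss}, Fisher, Larsen, Spatzier and Stover studied its linear representations in characteristic $p$. For $p\ge 5$ they embedded $\pi_g$ into $\PGL_2(K)$ for a field $K$ of transcendence degree two over $\bF_p$, and Button \cite{button} did this for every $p$. They raised the problem of replacing $K$ by a global field. To our knowledge no faithful representation of $\pi_g$ over a global field of positive characteristic has been found in any dimension. In this paper we construct one for every $p$. We also show that $\pi_g$ is a discrete linear group over every non-archimedean local field, and that both statements hold for a large class of other groups.

We first recall the classical situation. The group $\pi_g$ is a discrete subgroup of $\PGL_2(\bR)$. The discrete faithful representations form an open set, and some of them are defined over number fields. Over a non-archimedean local field $k$ the first step fails, since a torsion-free discrete subgroup of $\SL_2(k)$ acts freely on a tree and is therefore free \cite{serre}. Anosov representations give nothing in higher rank either, because the flag varieties over $k$ are totally disconnected. In fact few discrete subgroups of $\SL_n(k)$ are known. Douba, Kubrak and Tsouvkas \cite{dkt} recently found $\bZ^2*\bZ$ in $\SL_3(k)$, and this seems to have been the first finitely generated example which is not virtually isomorphic to a lattice. The local and the global problem are related: a finitely generated linear group over a global field of characteristic $p$ embeds into some $\GL_n(\bF_p[t])$, which is discrete in $\GL_n(\bF_p(\!(t^{-1})\!))$.

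Now let $\cG$ be a finite graph and $W$ the associated right-angled Coxeter group. On the free $\bZ[t]$-module with a basis $e_C$ indexed by the cliques of $\cG$ we let a vertex $v$ act by
\begin{equation}
\label{eqn:intro}
e_C\ \longmapsto\ \left\{\begin{array}{ll} -e_C & \mbox{if $v\in C$,}\\ e_C+t\,e_{v*C} & \mbox{if $v\notin C$.}\end{array}\right.
\end{equation}
Here $v*C$ consists of $v$ and of the neighbours of $v$ in $C$. This is a representation of $W$. The degree in $t$ of the matrix of $w\in W$ is the length of $w$, and it remains so modulo every prime (Theorem \ref{theorem:coxeter}). The pentagon yields a homomorphism
\begin{equation}
\label{eqn:main}
\pi_g\lra \SL_{10}(\bZ[t])
\end{equation}
with the following properties (Theorem \ref{theorem:surface}).

\medskip
\noi {\it The reduction of {\rm (\ref{eqn:main})} modulo any prime is injective. If $k$ is a non-archimedean local field and $\tau\in k$ with $|\tau|>1$, then $t\mapsto\tau$ gives a discrete and undistorted embedding of $\pi_g$ into $\SL_{10}(k)$. All nearby representations are discrete, faithful and undistorted as well.}
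\medskip

\noi Thus $\pi_g$ is a subgroup of $\SL_{10}(\bF_p[t])$, and it acts freely and properly on the Bruhat--Tits building of $\SL_{10}(\bQ_p)$. With larger matrices the same is true for right-angled Artin groups and for fundamental groups of closed hyperbolic $3$-manifolds (Corollary \ref{corollary:special}). The authors of \cite{flss} were mainly interested in representations of dimension two, which lead to actions on products of trees. That case is not settled here.

We prove two further results. The first is that the class of discrete linear groups over $k$, and the class of finitely generated linear groups over $\bF_p(t)$, are closed under graph products (Theorem \ref{theorem:graphproduct}). Hsu and Wise \cite{hsuwise} had asked whether graph products of linear groups are linear. Berlai and de la Nuez Gonz\'alez \cite{berlai} showed this after adjoining several transcendental elements to the ring of coefficients, whereas we adjoin none. The second result concerns the inner forms of $\GL_n$. If $D$ is any central simple algebra of degree $n\ge 10$ over a global field, then $D^*$ contains a group $\pi_g$ which is discrete at a prescribed split finite place (Theorem \ref{theorem:division}). In particular there are irreducible cocompact lattices in every positive characteristic which contain surface groups.

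The proofs rest on a comparison of leading terms. In the usual reflection representation of $W$ a leading coefficient is a sum over many paths, and such a sum can vanish modulo $p$. In (\ref{eqn:intro}) the coefficient of $t$ sends each basis vector to a basis vector or to zero, so nothing can cancel. For general vertex groups we exclude cancellation by means of a linear form with coefficients in an unramified extension of $k$. Since only leading terms matter, faithfulness is an open condition. This is what allows us to pass from the matrix algebra to $D$.

Several ingredients have well-known predecessors. Leading terms were used by Nisnevich \cite{nisnevich} and Shalen \cite{shalen} to represent free products and amalgams. The substitution $v\mapsto 1+x_v$ with partially commuting $x_v$ is the Magnus embedding (compare \cite{duchampkrob}). The rule $C\mapsto v*C$ is the standard automaton which recognizes reduced words in $W$, and the shape of (\ref{eqn:intro}) is that of the $W$-graph representations of Kazhdan and Lusztig \cite{kl}. The convex polygons of section \ref{subsection:double} go back to Scott \cite{scott}.

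Section \ref{section:local} treats graph products. In section \ref{section:coxeter} we study (\ref{eqn:intro}) and apply it to virtually special groups and to surface groups. Section \ref{section:division} deals with central simple algebras. Two standard facts about matrices are proved in the appendix.

\paragraph{Notation}

Throughout, $k$ is a non-archimedean local field of any characteristic, with absolute value $|\cdot|$ and ring of integers $\cO$. For a vector or a matrix $x$ over $k$ we let $\|x\|$ be the largest absolute value of an entry. Thus $\|xy\|\le\|x\|\,\|y\|$ and $\|x\otimes y\|=\|x\|\,\|y\|$. We write $x\otimes\lambda$ for the endomorphism $y\mapsto\lambda(y)x$ when $x$ is a vector and $\lambda$ a linear form.

A representation $\sigma: H\to\GL_n(k)$ of a finitely generated group is called {\it undistorted} if there are constants $c,c'>0$ such that
\[
\log\max(\|\sigma(h)\|,\|\sigma(h)^{-1}\|)\ \ge\ c\,|h|-c'\qquad\mbox{for all $h\in H$,}
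\]
where $|h|$ is the word length.

The letter $\cG$ denotes a finite graph without loops or multiple edges. We write $u\sim v$ if the vertices $u,v$ are adjacent; in particular $v\not\sim v$. A {\it clique} is a possibly empty set of pairwise adjacent vertices. Commutators are $[x,y]=xyx^{-1}y^{-1}$.

\section{Local theory of graph products}
\label{section:local}

\subsection{Basic definitions}

Suppose that a group $G_v$ is given for each vertex $v$ of $\cG$. The {\it graph product} $G$ is the quotient of the free product of the $G_v$ by the relations $[G_u,G_v]=1$ for $u\sim v$. An expression $g=g_1\cdots g_r$ with $1\ne g_i\in G_{v_i}$ is called {\it reduced} if for all $i<j$ with $v_i=v_j$ there is an index $l$ with $i<l<j$, $v_l\ne v_i$ and $v_l\not\sim v_i$. An expression with $r$ minimal is reduced, since otherwise two of its factors could be moved together and multiplied.

\begin{definition}
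\label{definition:marked}
A marked representation of a group $H$ over $k$ is a triple $(\sigma,e,\xi)$ consisting of a homomorphism $\sigma: H\to\GL_n(k)$, a vector $e\in\cO^n$ and a linear form $\xi$ on $k^n$ with coefficients in $\cO$, such that $\xi(e)=1$ and
\[
|\xi(\sigma(h)e)|=\|\sigma(h)\|>1\qquad\mbox{for all $h\ne 1$.}
\]
\end{definition}

In this case $\sigma(h)\notin\GL_n(\cO)$ for $h\neq 1$, so $\sigma$ is faithful and has discrete image. Moreover
\begin{equation}
\label{eqn:marked}
|\xi((\sigma(h)-1)e)|=\|\sigma(h)-1\|=\|\sigma(h)\|\qquad\mbox{for all $h\ne 1$.}
\end{equation}

\subsection{Unramified base change}

\begin{lemma}
\label{lemma:marking}
Let $H$ be a discrete subgroup of $\GL_n(k)$ and let $k'/k$ be an unramified extension of finite degree $\ge n^2$. Then $H$ has a marked representation $(\sigma,e,\xi)$ over $k'$ with $\|\sigma(h)\|\ge\|h\|$ for all $h\in H$.
\end{lemma}

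{\em Proof.} Since $H$ is discrete there exists $\tau\in k$ with $|\tau|>1$ and $|\tau|\,\|h-1\|>1$ for all $h\ne1$. We let $H$ act on $M_n(k')\oplus k'$ by
\[
\sigma(h)(x,c)=(hx+c\,\tau(h-1),\,c).
\]
This is a representation because $h(h'-1)+(h-1)=hh'-1$. The entries of $\sigma(h)$ are $0$, $1$ and the entries of $h$ and of $\tau(h-1)$. As $\|h\|\le\max(1,\|h-1\|)$ we get $\|\sigma(h)\|=|\tau|\,\|h-1\|>1$ for $h\ne 1$.

Choose $n^2$ integers $\omega_{ij}$ of $k'$ whose residue classes are linearly independent over the residue field of $k$. Then
\[
\Bigl|\sum_{i,j}\omega_{ij}x_{ij}\Bigr|=\|x\|\qquad\mbox{for all $x\in M_n(k)$.}
\]
Put $e=(0,1)$ and $\xi(x,c)=c+\sum\omega_{ij}x_{ij}$. Since $\sigma(h)e=(\tau(h-1),1)$ and $\tau(h-1)\in M_n(k)$, we obtain $|\xi(\sigma(h)e)|=|\tau|\,\|h-1\|$ for $h\ne1$.\eproof

\subsection{Tensor products}

Let $(\sigma_v,e_v,\xi_v)$ be a marked representation of $G_v$ on $E_v=k^{n_v}$ for each vertex $v$. Put
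\[
E=\bigotimes_v E_v,\qquad e=\bigotimes_v e_v,\qquad \xi=\bigotimes_v\xi_v.
\]
We regard an endomorphism of $E_v$ as an endomorphism of $E$ which acts on the factor $v$. The endomorphism $P_v: x\mapsto\xi_v(x)e_v$ of $E_v$ is an idempotent with entries in $\cO$. Define
\begin{equation}
\label{eqn:rho}
Q_v=\prod_{u\ne v,\ u\not\sim v}P_u,\qquad\quad \rho(g)=1+(\sigma_v(g)-1)Q_v\quad\mbox{for $g\in G_v$.}
\end{equation}

\begin{proposition}
\label{proposition:tensor}
Formula {\rm (\ref{eqn:rho})} defines a marked representation $(\rho,e,\xi)$ of the graph product $G$. If $g=g_1\cdots g_r$ is reduced then
\[
\|\rho(g)\|=\prod_{i=1}^r\|\sigma_{v_i}(g_i)\|.
\]
\end{proposition}

{\em Proof.} The operator $Q_v$ is an idempotent which commutes with $\sigma_v(G_v)$. Hence $g\mapsto\rho(g)=\sigma_v(g)Q_v+(1-Q_v)$ is a homomorphism on $G_v$. For $g\in G_v$ put $X(g)=\rho(g)-1$. This is a tensor product of endomorphisms of the $E_u$. Its factor at $u$ is $\sigma_v(g)-1$ if $u=v$, it is $1$ if $u\sim v$, and it is $P_u$ otherwise. If $v\sim v'$, $g\in G_v$ and $g'\in G_{v'}$, then the factors of $X(g)$ and $X(g')$ commute at every vertex. So $\rho$ extends to $G$.

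Let $g=g_1\cdots g_r$ be reduced with $r\geq 1$, and put $\nu=\prod_i\|\sigma_{v_i}(g_i)\|>1$. We expand $\rho(g)=\prod_i(1+X(g_i))$. Since $\|X(g_i)\|\le\|\sigma_{v_i}(g_i)\|$ and each of the latter numbers is $>1$, we have
\[
\rho(g)=T+T',\qquad T=X(g_1)\cdots X(g_r),\qquad \|T\|\le\nu,\qquad\|T'\|<\nu.
\]
It therefore suffices to show that $|\xi(Te)|=\nu$.

We have $T=\bigotimes_uT_u$. Here $T_u$ is the product, in the order of the indices, of the factors $\sigma_u(g_i)-1$ for $v_i=u$ and the factors $P_u$ for $v_i\ne u$, $v_i\not\sim u$. As the expression is reduced, any two factors of the first kind are separated by a factor of the second kind. Using $P_ue_u=e_u$ and $\xi_u\circ P_u=\xi_u$ we find
\[
\xi_u(T_ue_u)=\prod_{i:\,v_i=u}\xi_u\bigl((\sigma_u(g_i)-1)e_u\bigr).
\]
Now take the product over all $u$ and apply (\ref{eqn:marked}).\eproof

\begin{theorem}
\label{theorem:graphproduct}
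Let $G$ be the graph product of groups $G_v$ over a finite graph.

\noi (a) If every $G_v$ is a discrete subgroup of some $\GL_n(k)$, then $G$ embeds as a discrete subgroup into some $\SL_N(k)$. If the $G_v$ are finitely generated and undistorted, then the embedding can be chosen to be undistorted.

\noi (b) If every $G_v$ is a subgroup of some $\GL_n(\bF_p[t])$, then $G$ embeds into some $\SL_N(\bF_p[t])$.

\noi (c) If every $G_v$ is finitely generated and linear over a global field of characteristic $p$, then $G$ embeds into some $\SL_N(\bF_p[t])$.
\end{theorem}

{\em Proof.} (a) After adding the contragredient representation we may assume that $\|g\|=\|g^{-1}\|$ on each $G_v$. Choose an unramified extension $k'/k$ to which Lemma \ref{lemma:marking} applies for all $v$. By Proposition \ref{proposition:tensor}, $G$ has a marked representation $\rho$ over $k'$. We restrict scalars to $k$ and add the contragredient. The result is faithful, discrete and of determinant $1$.

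Suppose that the $G_v$ are undistorted. For $1\ne g\in G_v$ the number $\log\|\sigma_v(g)\|$ is at least $\log\|g\|$, and it is bounded below by a positive constant since the valuation is discrete. Hence $\log\|\sigma_v(g)\|\ge c\,|g|$ for some $c>0$. For a reduced expression in $G$ we get $\log\|\rho(g)\|\ge c\sum_i|g_i|\ge c\,|g|$.

(b) We apply this construction to $k=\bF_p(\!(t^{-1})\!)$ and $k'=\bF_q(\!(t^{-1})\!)$ for a large power $q$ of $p$. In the proof of Lemma \ref{lemma:marking} we can take $\tau=t$ and $\omega_{ij}\in\bF_q$. Then $\rho$ has entries in $\bF_q[t]$, which is a free $\bF_p[t]$-module of finite rank.

(c) The entries of the elements of $G_v$ lie in a finitely generated subring $R$ of the global field, which we may assume to be infinite. By Noether normalization $R$ is a finite module over a polynomial ring $\bF_p[t]$. It is torsion-free, hence free. Thus (b) applies.\eproof

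\section{Right-angled Coxeter groups}
\label{section:coxeter}

In this section $W$ is the graph product of groups of order two over $\cG$. We identify a vertex with the corresponding generator and write $\ell(w)$ for the length of $w\in W$. Let $\bZ/2\bZ$ act on a plane with basis $e,f$ by $e\mapsto e+tf$, $f\mapsto -f$, and put $\xi(e)=\xi(f)=1$. Then (\ref{eqn:rho}) has (\ref{eqn:intro}) as a subrepresentation. We treat the latter directly, because we need its leading terms.

\subsection{The clique representation}

Let $M$ be the free $\bZ[t]$-module with basis $e_C$, where $C$ runs through the cliques of $\cG$. For a vertex $v\notin C$ put $v*C=\{v\}\cup\{u\in C\mid u\sim v\}$. Define endomorphisms $J_v$ and $N_v$ of $M$ by
\[
J_ve_C=\left\{\begin{array}{rl}-e_C&\mbox{if $v\in C$,}\\ e_C&\mbox{if $v\notin C$,}\end{array}\right.
\qquad
N_ve_C=\left\{\begin{array}{ll}0&\mbox{if $v\in C$,}\\ e_{v*C}&\mbox{if $v\notin C$.}\end{array}\right.
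\]

\begin{lemma}
\label{lemma:relations}
The assignment $v\mapsto J_v+tN_v$ defines a representation $\rho$ of $W$ on $M$.
\end{lemma}

{\em Proof.} We have $J_v^2=1$, $N_v^2=0$, $J_vN_v=-N_v$ and $N_vJ_v=N_v$. Hence $(J_v+tN_v)^2=1$. Let $u\sim v$. Clearly $J_u$ commutes with $J_v$. It commutes with $N_v$ because $u\in v*C$ if and only if $u\in C$. Finally $N_uN_ve_C$ is zero if $C$ meets $\{u,v\}$. Otherwise it is the basis vector of the clique which consists of $u$, $v$ and their common neighbours in $C$. This description is symmetric in $u$ and $v$.\eproof

For a word $w=v_1\cdots v_r$ of minimal length put $N_w=N_{v_1}\cdots N_{v_r}$. Then
\begin{equation}
\label{eqn:leading}
\rho(w)=t^{\ell(w)}N_w+\mbox{terms of lower degree}.
\end{equation}
In particular $N_w$ depends only on the element $w\in W$. Define cliques
\[
L(w)=\{v_i\mid v_j\sim v_i\mbox{ for all }j<i\},\qquad R(w)=\{v_i\mid v_j\sim v_i\mbox{ for all }j>i\}.
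\]
These are the usual descent sets: $L(w)=\{v\mid\ell(vw)<\ell(w)\}$ and $R(w)=L(w^{-1})$ (see \cite{davis}, chapters 3 and 4). For a clique $C$ let $C_w$ be the set of those $u\in C$ which are adjacent to all letters of $w$.

\begin{lemma}
\label{lemma:automaton}
We have $N_we_C=0$ if $C\cap R(w)\ne\emptyset$, and $N_we_C=e_{L(w)\cup C_w}$ otherwise.
\end{lemma}

{\em Proof.} This is clear for $w=1$. Let $w=vw'$ be a word of minimal length and assume the assertion for $w'$. By minimality $v\notin L(w')$. We have $L(w)=v*L(w')$. Moreover $R(w)=R(w')\cup\{v\}$ if $v$ is adjacent to all letters of $w'$, and $R(w)=R(w')$ otherwise.

If $C$ meets $R(w')$ then $N_we_C=0$, as claimed. If not, then $N_{w'}e_C=e_{L(w')\cup C_{w'}}$. This vector is killed by $N_v$ exactly if $v\in C_{w'}$, that is, exactly if $C$ meets $R(w)$. Otherwise it is mapped to the basis vector of $v*(L(w')\cup C_{w'})=L(w)\cup C_w$.\eproof

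For $\tau\in k$ we denote by $\rho_\tau$ the specialization $t\mapsto\tau$ of $\rho$.

\begin{theorem}
\label{theorem:coxeter}
(a) For every prime $p$ and every $w\in W$ the matrix $\rho(w)$ modulo $p$ has degree $\ell(w)$. In particular $\rho$ is faithful modulo $p$.

\noi (b) If $|\tau|>1$ then $\|\rho_\tau(w)\|=|\tau|^{\ell(w)}$ for all $w\in W$. In particular $\rho_\tau$ is faithful, discrete and undistorted.
\end{theorem}

{\em Proof.} By Lemma \ref{lemma:automaton} all entries of $N_w$ are $0$ or $1$, and $N_we_\emptyset\ne0$. Both statements now follow from (\ref{eqn:leading}).\eproof

\subsection{Virtually special groups}

\begin{corollary}
\label{corollary:special}
Let $G$ be a group with a subgroup $G_0$ of finite index which embeds into a finitely generated right-angled Artin or right-angled Coxeter group. Then there is a homomorphism $G\to\SL_n(\bZ[t])$, for some $n$, with the following properties.

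\noi (i) Its reduction modulo every prime is injective.

\noi (ii) For every $k$ and every $\tau\in k$ with $|\tau|>1$ its specialization at $\tau$ is faithful and discrete. It is undistorted if $G_0$ is finitely generated and quasi-isometrically embedded.
\end{corollary}

{\em Proof.} A finitely generated right-angled Artin group is a subgroup of finite index of a right-angled Coxeter group \cite{dj}. So we may assume $G_0\subseteq W$. Let $\sigma$ be the representation of $G$ induced from $\rho|_{G_0}$. Its first diagonal block is $\rho(g)$ for $g\in G_0$ and zero for $g\notin G_0$. Hence $\|\sigma_\tau(g)-1\|\ge1$ for all $g\ne1$, and $\|\sigma_\tau(g)\|\ge|\tau|^{\ell(g)}$ for $g\in G_0$. Thus $\sigma\oplus\det(\sigma)^{-1}$ satisfies (ii). For (i) take $k=\bF_p(\!(t^{-1})\!)$ and $\tau=t$.\eproof

\begin{remark}
\rm The hypothesis holds for all finitely generated Coxeter groups \cite{hw2}. It holds, with a quasi-isometric embedding, for every group which is virtually the fundamental group of a compact special cube complex \cite{hw1}. By Agol's theorem \cite{agol} this includes all hyperbolic groups which act properly and cocompactly on a CAT(0) cube complex, and in particular the fundamental groups of all closed hyperbolic $3$-manifolds.
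\end{remark}

\subsection{Surface groups}
\label{subsection:surface}

From now on $\cG$ is the cycle of length five. Thus $W$ is the group generated by the reflections in the sides of a right-angled pentagon $P$ in the hyperbolic plane. The ten non-empty cliques span a submodule of $M$ which is stable under all $J_v$ and $N_v$, and from now on $\rho$ and $N_w$ denote the restrictions to it. There is always a vertex outside $R(w)$, so that $N_w$ is still a non-zero matrix with entries $0$ and $1$. Hence Theorem \ref{theorem:coxeter} remains true. Each vertex lies in three cliques, so $\det\rho(w)=(-1)^{\ell(w)}$.

Fix $\tau\in k$ with $|\tau|>1$. For $n\ge10$ let $\rho^{(n)}$ be the direct sum of $\rho_\tau$ and the trivial representation of dimension $n-10$.

\begin{proposition}
\label{proposition:stable}
Let $H$ be a subgroup of finite index of $W$ and let $n\ge10$. There is an open neighbourhood $\cU$ of $\rho^{(n)}|_H$ in $\Hom(H,\GL_n(k))$ such that
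\[
\|\sigma(h)\|=|\tau|^{\ell(h)}\qquad\mbox{for all $\sigma\in\cU$ and $h\in H$.}
\]
\end{proposition}

{\em Proof.} We extend the $N_w$ by zero to $n\times n$ matrices. Choose representatives $r(x)$ of the cosets $x\in H\backslash W$ with $r(H)=1$. For a homomorphism $\sigma:H\to\GL_n(k)$, a coset $x$ and a vertex $v$ put
\[
B_\sigma(x,v)=\rho^{(n)}(r(x))^{-1}\ \sigma\bigl(r(x)\,v\,r(xv)^{-1}\bigr)\ \rho^{(n)}(r(xv)).
\]
Let $\cU$ be defined by the finitely many open conditions $\|B_\sigma(x,v)-\tau N_v\|<|\tau|$. For $\sigma=\rho^{(n)}|_H$ we have $B_\sigma(x,v)=\rho^{(n)}(v)$, so this representation lies in $\cU$.

Let $\sigma\in\cU$ and let $h=v_1\cdots v_r\in H$ with $r=\ell(h)$. With $x_i=Hv_1\cdots v_i$ we have $x_0=x_r=H$ and therefore
\[
\sigma(h)=B_\sigma(x_0,v_1)\,B_\sigma(x_1,v_2)\cdots B_\sigma(x_{r-1},v_r).
\]
Hence $\tau^{-r}\sigma(h)$ has entries in $\cO$ and is congruent to $N_h$ modulo the maximal ideal. The reduction of $N_h$ is not zero.\eproof

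\begin{theorem}
\label{theorem:surface}
For every $g\ge2$ there is a homomorphism $\pi_g\to\SL_{10}(\bZ[t])$ with the following properties.

\noi (a) For every prime $p$ it induces an embedding of $\pi_g$ into $\SL_{10}(\bF_p[t])$.

\noi (b) For every $k$ and every $\tau\in k$ with $|\tau|>1$ its specialization at $\tau$ has a neighbourhood in $\Hom(\pi_g,\GL_{10}(k))$ which consists of faithful, discrete and undistorted representations.
\end{theorem}

{\em Proof.} Colour the vertices of $\cG$ with the three basis vectors of $(\bZ/2\bZ)^3$ in such a way that adjacent vertices get different colours. This defines a surjection $W\to(\bZ/2\bZ)^3$. Its kernel $W_0$ consists of elements of even length. It is torsion-free, since each finite subgroup of $W$ is conjugate to a subgroup of the stabilizer of a corner of $P$. So $W_0$ is the fundamental group of a closed orientable hyperbolic surface of area $8\cdot\frac{\pi}{2}$, that is, $W_0\cong\pi_2$. The group $\pi_g$ is a subgroup of index $g-1$ of $\pi_2$. We restrict $\rho$ to it and apply Theorem \ref{theorem:coxeter} and Proposition \ref{proposition:stable}.\eproof

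\section{Surface subgroups of central simple algebras}
\label{section:division}

We keep the notation of section \ref{subsection:surface}. The group $W$ does not embed into the multiplicative group of a division algebra, which has at most one element of order two. We shall find a surface subgroup of $W$ whose representations can be parametrized, near a point of $\cU$, by free choices of matrices and polynomials.

\subsection{A double with irreducible half}
\label{subsection:double}

\begin{lemma}
\label{lemma:double}
There are a compact orientable surface of arbitrarily large genus $m$ with $b\ge1$ boundary components, an embedding of its fundamental group
\[
A=\Bigl\langle\alpha_1,\beta_1,\ldots,\alpha_m,\beta_m,c_1,\ldots,c_b\ \Big|\ \prod_{i=1}^m[\alpha_i,\beta_i]\cdot c_1\cdots c_b=1\Bigr\rangle
\]
into $W$, and reflections $s_1,\ldots,s_b\in W$ with $[s_j,c_j]=1$, such that the following holds.

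\noi (i) Let $\Lambda=\langle A,z_1,\ldots,z_b\mid[z_j,c_j]=1\rangle$ and let $\phi:\Lambda\to W$ be the inclusion on $A$ and map $z_j$ to $s_j$. Then there are a subgroup $H\cong\pi_g$ of finite index in $W$ and a homomorphism $\iota:H\to\Lambda$ such that $\phi\circ\iota$ is the inclusion.

\noi (ii) The restriction of $\rho_\tau$ to $A$ is absolutely irreducible.
\end{lemma}

{\em Proof.} We work in the Poincar\'e disc, with the origin in the interior of $P$. The translates of $P$ are called chambers and the fixed lines of the reflections in $W$ are called walls. Let $\cH_v$ be the open half-plane which is bounded by the wall of the generator $v$ and does not meet $P$. Then $v\in L(w)$ if and only if the interior of $wP$ lies in $\cH_v$.

The five arcs at infinity of the $\cH_v$ cover the circle. Two of them overlap if the vertices are adjacent, and they have disjoint closures otherwise. Hence for each non-empty clique $C$ we can choose a point $y_C$ of the circle and a neighbourhood $U_C$ of $y_C$ in the closed disc such that $U_C$ meets none of the five walls and its part in the open disc lies in $\cH_v$ exactly for $v\in C$.

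Suppose that $r$ is a reflection in $W$ with $rP\subseteq U_C$. Then $L(r)=R(r)=C$. No vertex $u$ is adjacent to all letters of $r$, for otherwise $r$ would commute with $u$ and $rP$ would have a side on the wall of $u$. Let $\lambda_C$ be the linear form with $\lambda_C(e_{C'})=1$ if $C\cap C'=\emptyset$ and $\lambda_C(e_{C'})=0$ otherwise. Lemma \ref{lemma:automaton} gives
\begin{equation}
\label{eqn:rankone}
N_r=e_C\otimes\lambda_C.
\end{equation}

Every disc about the origin is contained in a compact convex polygon $\Omega$ which is a union of chambers (\cite{scott}, section 3). Such a polygon is right-angled. The ray from the origin to $y_C$ leaves $\Omega$ through some side. The half-plane beyond this side has $y_C$ in its closure, and its euclidean diameter tends to zero as the disc grows. So for a large disc it lies in $U_C$ for every $C$, and the reflection $r_C$ in this side satisfies (\ref{eqn:rankone}). The polygon $\Omega$ has a further side, for instance one which is met by the wall of a generator. Let $A_0\subseteq W$ be generated by the reflections in all sides of $\Omega$ except this further one. Then $r_C\in A_0$ for all $C$.

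As $\Omega$ is right-angled, $A_0\Omega$ is a convex region whose boundary is a disjoint union of walls. Let $A$ be a subgroup of finite index of $A_0\cap W_0$, where $W_0$ is as in the proof of Theorem \ref{theorem:surface}. Then $\Sigma=A\backslash A_0\Omega$ is a compact orientable hyperbolic surface with non-empty geodesic boundary. Its genus becomes arbitrarily large when we pass to finite regular coverings in which all boundary curves are unwrapped sufficiently often.

(i) Choose standard generators of $A$. Then $c_j$ is a translation along a wall in the boundary of $A_0\Omega$, and we let $s_j$ be the reflection in this wall. The double of $\Sigma$ is a closed orientable hyperbolic surface. Its fundamental group is generated by $A$, a second copy $A'$ of $A$ and elements $d_1=1,d_2,\ldots,d_b$, with the relations $d_jc_jd_j^{-1}=c_j'$. Its holonomy is given by
\[
a\mapsto a,\qquad a'\mapsto s_1as_1,\qquad d_j\mapsto s_1s_j\qquad(a\in A).
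\]
It identifies this group with a cocompact subgroup $H$ of $W$, which therefore has finite index. We define $\iota$ by $a\mapsto a$, $a'\mapsto z_1az_1^{-1}$ and $d_j\mapsto z_1z_j^{-1}$. The relations are respected because $z_j$ commutes with $c_j$.

(ii) We may replace $k$ by a finite extension. Let $V\subseteq k^{10}$ be a non-zero $A$-stable subspace and let $\overline V$ be the reduction of $V\cap\cO^{10}$. It has the same dimension as $V$. Let $C,C'$ be disjoint non-empty cliques. By (\ref{eqn:leading}) and (\ref{eqn:rankone}) a scalar multiple of $\rho_\tau(r_Cr_{C'})$ is integral and reduces to $e_C\otimes\lambda_{C'}$. This operator is idempotent, and some positive power of $r_Cr_{C'}$ lies in $A$. Therefore $\overline V$ is stable under $e_C\otimes\lambda_{C'}$.

We claim that the ten forms $\lambda_C$ have no common zero $x\neq 0$ over any field. For a clique $B$ let $\mu_B$ be the sum of the coordinates $x_C$ with $C\supseteq B$, and put $\mu=\mu_\emptyset$. Then
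\[
\lambda_{\{u\}}(x)=\mu-\mu_{\{u\}},\qquad\lambda_{\{u,v\}}(x)=\mu-\mu_{\{u\}}-\mu_{\{v\}}+\mu_{\{u,v\}}.
\]
If these vanish then all $\mu_B$ are equal to $\mu$. So the five coordinates of $x$ at the edges are $\mu$ and the five coordinates at the vertices are $-\mu$. Summing up we get $\mu=0$, hence $x=0$.

Thus some $\lambda_{C'}$ does not vanish on $\overline V$, and so $\overline V$ contains a basis vector $e_C$. Let $C''$ be any non-empty clique. Since $\cG$ has five vertices, there is a vertex $v\notin C\cup C''$. Applying $e_{C''}\otimes\lambda_{\{v\}}$ to $e_C$ we see that $e_{C''}\in\overline V$. Hence $V=k^{10}$.\eproof

\subsection{Passage to inner forms}

\begin{theorem}
\label{theorem:division}
Let $F$ be a global field and $D$ a central simple $F$-algebra of dimension $n^2$ with $n\ge10$. Let $k$ be the completion of $F$ at a non-archimedean place where $D$ splits, and fix an isomorphism $D\otimes_Fk\cong M_n(k)$. Then for some $g\ge2$ there is a homomorphism $\pi_g\to D^*$ whose composite with $D^*\to\GL_n(k)$ is faithful, discrete and undistorted.
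\end{theorem}

{\em Proof.} Choose $A$, $\Lambda$ and $H$ as in Lemma \ref{lemma:double}, with $20m-20\ge n-10$, and let $\cU$ be as in Proposition \ref{proposition:stable}. The set
\[
\cV=\{\theta\in\Hom(\Lambda,\GL_n(k))\mid\theta\circ\iota\in\cU\}
\]
is open and contains $\theta_0=\rho^{(n)}\circ\phi$. It suffices to find an element of $\cV$ with values in $D^*$. We reach it from $\theta_0$ by three small deformations. Put $Y_j=\theta_0(c_j)$ and $Z_j=\theta_0(z_j)$.

\medskip
\noi {\it Step 1. There is $\theta_1\in\cV$ with $\theta_1(c_j)=Y_j$ and $\theta_1(z_j)=Z_j$ for all $j$, such that only the scalars commute with $\theta_1(A)$.}

Let $V=k^{10}$ with the action of $A$ by $\rho_\tau$. Consider the cocycles $u:A\to V$ which vanish on all $c_j$. They are given by their values on the $\alpha_i$ and $\beta_i$, subject to ten linear equations, so they form a space of dimension at least $20m-10$. The coboundaries form a space of dimension at most $10$. Hence we find such cocycles $u_1,\ldots,u_{n-10}$ whose classes in $H^1(A,V)$ are linearly independent. Put $\theta_1(z_j)=Z_j$ and
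\[
\theta_1(a)=\left(\begin{matrix}\rho_\tau(a)&u_1(a)\ \cdots\ u_{n-10}(a)\\ 0&1_{n-10}\end{matrix}\right)\qquad\mbox{for $a\in A$.}
\]
This is a representation of $\Lambda$. It lies in $\cV$ after the $u_i$ have been multiplied by a small non-zero constant.

The group $\theta_1(A)$ fixes no non-zero vector. Indeed, if $(x,y)$ is fixed then $\sum y_iu_i$ is a coboundary, so $y=0$, and then $x=0$ by Lemma \ref{lemma:double} (ii). Let $T$ commute with $\theta_1(A)$. Since $V$ is absolutely irreducible and $A$ acts trivially on $k^n/V$, the map $T$ preserves $V$ and acts on it by a scalar $c$. The image of $T-c$ is a quotient of $k^n/V$, so it consists of fixed vectors. Hence $T=c$.

\medskip
\noi {\it Step 2. There are $\theta_2\in\cV$ and polynomials $f_j\in k[X]$ with $\theta_2(z_j)=f_j(\theta_2(c_j))$ for all $j$.}

The matrix $Z_j$ is conjugate to some $\rho^{(n)}(v)$, so $Z_j-1$ has rank at most $3$. By Lemma \ref{lemma:cyclic} there are matrices $Y_j'$, arbitrarily close to $Y_j$, with $\det Y_j'=\det Y_j$ and $Z_j=f_j(Y_j')$ for some $f_j\in k[X]$. By Step 1 and Lemma \ref{lemma:submersion} we can then solve
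\[
\prod_{i=1}^m[a_i,b_i]\cdot\prod_{j=1}^bg_jY_j'g_j^{-1}=1
\]
with $a_i$, $b_i$, $g_j$ arbitrarily close to $\theta_1(\alpha_i)$, $\theta_1(\beta_i)$, $1$. Define $\theta_2$ by
\[
\alpha_i\mapsto a_i,\qquad\beta_i\mapsto b_i,\qquad c_j\mapsto g_jY_j'g_j^{-1},\qquad z_j\mapsto g_jZ_jg_j^{-1}.
\]

\medskip
\noi {\it Step 3. There is $\theta_3\in\cV$ with values in $D^*$.}

The group $A$ is free because $b\ge1$, and $D^*$ is dense in $\GL_n(k)$. So there are homomorphisms $\theta_3:A\to D^*$ arbitrarily close to $\theta_2|_A$. Choose $f_j'\in F[X]$ of the same degree as $f_j$ and with coefficients close to those of $f_j$. Put $\theta_3(z_j)=f_j'(\theta_3(c_j))$. This element of $D$ commutes with $\theta_3(c_j)$. It is close to $\theta_2(z_j)$, and in particular invertible. Thus $\theta_3$ extends to a homomorphism $\Lambda\to D^*$, which lies in $\cV$ if the approximations are good enough.\eproof

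\subsection{Application to cocompact lattices}

Let $D$ be a central division algebra over a global field $F$, and let $\mathbf G$ be the algebraic group $\PGL_1(D)$, embedded into some $\GL_N$ over $F$. Let $S$ be a finite non-empty set of places which contains the archimedean ones, and let $\cO_S$ be the ring of $S$-integers. Since $\mathbf G$ is anisotropic, $\mathbf G(\cO_S)$ is a cocompact lattice in $\prod_{x\in S}\mathbf G(F_x)$ (see \cite{margulis}, I.3.2).

\begin{corollary}
\label{corollary:lattice}
Suppose that $D$ has degree at least $10$. Then the cocompact lattice $\mathbf G(\cO_S)$ contains a group $\pi_g$ with $g\ge 2$ for all sufficiently large $S$.
\end{corollary}

{\em Proof.} The algebra $D$ splits at almost all places, so $D^*$ contains some $\pi_g$ by Theorem \ref{theorem:division}. This group has trivial centre and therefore injects into $\mathbf G(F)=D^*/F^*$. Being finitely generated it lies in $\mathbf G(\cO_S)$ for large $S$.\eproof

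\begin{remark}
\rm The proof gives no control over $S$. In particular it does not produce surface subgroups in cocompact lattices of a single group $\PGL_n(k)$. We also do not claim that the number $10$ is optimal in Theorem \ref{theorem:surface} or Theorem \ref{theorem:division}.
\end{remark}

\section{Appendix}

\subsection{Commuting matrices}

The following is a variant, with fixed determinant, of the classical argument for the irreducibility of the variety of commuting pairs (compare \cite{mt}).

\begin{lemma}
\label{lemma:cyclic}
Let $Y,Z\in\GL_n(k)$ commute and suppose that $Z-1$ has rank less than $n/2$. Then every neighbourhood of $Y$ contains a matrix $Y'$ with $\det Y'=\det Y$ and $Z\in k[Y']$.
\end{lemma}

{\em Proof.} Choose a vector $x$ in the kernel of $Z-1$ which is not in its image, and a linear form $\lambda$ which vanishes on this image and satisfies $\lambda(x)=1$. Then $\varepsilon=x\otimes\lambda$ is an idempotent of rank one which commutes with $Z$. Let $\mathfrak z$ be the algebra of matrices commuting with $Z$, regarded as an affine space over $k$. On its open subset of invertible elements consider the morphism
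\[
\psi(X)=X\Bigl(1-\varepsilon+\frac{\det Y}{\det X}\,\varepsilon\Bigr).
\]
It takes values in $\mathfrak z$, we have $\det\psi(X)=\det Y$, and $\psi(X)=X$ if $\det X=\det Y$.

Call a matrix cyclic if its minimal polynomial has degree $n$. Over an algebraic closure of $k$ the algebra $\mathfrak z$ contains an invertible cyclic matrix: put $Z$ in Jordan form and change the eigenvalues of the blocks so that they become distinct and non-zero. After scaling, this matrix has determinant $\det Y$. Hence the set of $X$ for which $\psi(X)$ is cyclic is Zariski open in $\mathfrak z$ and not empty. So it has $k$-points $X$ arbitrarily close to $Y$. Put $Y'=\psi(X)$. Then $Y'$ is close to $\psi(Y)=Y$, and $Z$ is a polynomial in $Y'$ because it commutes with the cyclic matrix $Y'$.\eproof

\subsection{The surface relation}

The next lemma is the usual smoothness criterion for representation varieties of surface groups (compare \cite{goldman}). We give a proof which works in every characteristic.

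\begin{lemma}
\label{lemma:submersion}
Let $a_1,b_1,\ldots,a_m,b_m,Y_1,\ldots,Y_b\in\GL_n(k)$ satisfy $\prod_i[a_i,b_i]\prod_jY_j=1$, and suppose that only the scalars commute with all these matrices. Let $\cal N$ be a neighbourhood of $(a_1,\ldots,b_m,1,\ldots,1)$ in $\GL_n(k)^{2m+b}$. If the $Y_j'$ are sufficiently close to the $Y_j$ and $\det Y_j'=\det Y_j$, then there is $(a_1',\ldots,b_m',g_1,\ldots,g_b)\in\cal N$ with
\[
\prod_i[a_i',b_i']\prod_jg_jY_j'g_j^{-1}=1.
\]
\end{lemma}

{\em Proof.} The left hand side defines an analytic map $\GL_n(k)^{2m+b}\to\SL_n(k)$ which depends analytically on the $Y_j'$. By the implicit function theorem it suffices to show that, for $Y_j'=Y_j$, its differential at the given point has rank $n^2-1$. So let $T\in M_n(k)$ be orthogonal to the image of the differential with respect to the form $\tr(XX')$. We have to show that $T$ is scalar.

Replace $a_1$, respectively $b_1$, by its product with $1+\epsilon X$ on the left, where $\epsilon^2=0$. This shows that the image contains
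\[
X-\Ad(a_1b_1a_1^{-1})X\qquad\mbox{and}\qquad\Ad(a_1)X-\Ad([a_1,b_1])X
\]
for all $X\in M_n(k)$. Hence $T$ commutes with $y=a_1b_1a_1^{-1}$ and with $[a_1,b_1]a_1^{-1}=ya_1^{-1}y^{-1}$, and so with $a_1$ and $b_1$. Varying $a_i$ and $b_i$ gives the same expressions with index $i$, conjugated by the product of the preceding commutators. By induction $T$ commutes with this product, and therefore with $a_i$ and $b_i$. Finally, varying $g_j$ gives $X-\Ad(Y_j)X$, conjugated by the product of all preceding factors. By induction again $T$ commutes with every $Y_j$. Thus $T$ is scalar.\eproof

\end{document}
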